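\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\cF{\mathcal{F}}
\def\cU{\mathcal{U}}
\def\Ni{N^{\rm in}}
\def\No{N^{\rm out}}
\def\Li{\Lambda^{\rm in}}
\def\Lo{\Lambda^{\rm out}}
\def\one{\mathbf{1}}
\def\vs{\varsigma}
\def\os{o_*(1)}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Ohm's law in the Rayleigh gas]{Ohm's law and terminal velocity in the one-dimensional Rayleigh gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A particle of mass $M$ is pulled by a constant force $F$ through an infinite Maxwellian ideal gas on the line. The dynamics is Newtonian, and all recollisions are kept. We prove that for every $M$ and $F$ the particle moves ballistically. For small $F$ its mobility lies between two explicit constants, whose ratio is $4/\pi$. We also prove that the free molecular drag law gives the long time velocity with a relative error that tends to zero as $M\to\infty$, uniformly over all $F>0$. In particular the Einstein relation holds for a Brownian particle when the infinite time limit is taken first, the weak force limit second, and the large mass limit last.
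\end{abstract}

\maketitle

\section{Introduction}

The Rayleigh gas is the simplest mechanical model of Brownian motion. A distinguished particle, the \emph{tracer}, collides elastically with the particles of an infinite ideal gas, and randomness enters only through the initial data. We work on the line. The tracer has mass $M$, position $X_s$ and velocity $V_s$. The gas has unit density and temperature, and its particles have unit mass.

The equilibrium theory is classical. Holley \cite{Ho71} obtained an Ornstein--Uhlenbeck process in the limit $M\to\infty$. Sinai and Soloveichik \cite{SS86} and Sz\'asz and T\'oth \cite{ST86} showed that for fixed $M$ the limit points of $\E X_t^2/2t$ lie between $\sqrt{\pi/32}$ and $1/\sqrt{2\pi}$. In \cite{ST87} it was proved that $A^{-1/2}X_{At}$ converges to a Wiener process with diffusion coefficient
\begin{equation}\label{D}
D=\sqrt{\pi/32}
\end{equation}
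if $A\to\infty$ and $A^{1/2+\eps}\ll M\ll A$.

Much less is known when a constant force $F>0$ acts on the tracer. One expects it to reach a terminal velocity, at which the force is balanced by the drag of the gas. For small $F$ this velocity should be proportional to $F$ (Ohm's law), and the coefficient should be the diffusion coefficient (the Einstein relation). The obstacle is memory. A slow gas particle can hit the tracer again after an arbitrarily long time, and there is no explicit invariant measure to show that such particles do not pile up. Moreover, any error of fixed size, however small, dominates the drift as $F\to0$.

In \cite{BCF90}, Boldrighini, Cosimi and Frigio found numerical evidence for the Einstein relation in this model. The rigorous results that we know concern models with less memory. Boldrighini and Soloveitchik \cite{BS95,BS97} proved the existence of a drift and the Einstein relation for a rod in the plane, where transverse motion carries the gas particles away. On the line, drift was obtained for particles with finite lifetimes \cite{PSV99} and for sticky particles \cite{FNS00,FGS20}. Caprino, Marchioro and Pulvirenti \cite{CMP06} treated a body in a continuum gas, started near its terminal velocity. For the elastic Maxwellian model on the line we know of no published proof that the speed of the tracer is even positive.

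Here we prove Ohm's law, in the form of two-sided linear bounds, for every mass. For a heavy tracer we identify the terminal velocity up to a small \emph{relative} error, for all forces at once. No restriction is placed on the time, or on the size of $F$ in terms of $M$.

We compare the forced evolution with equilibrium through its Jacobian, and combine this with time reversal. This technique is used for Lorentz gases in \cite{CELS93,CZZ13}, and the identity \eqref{jac} that we need is a work relation of the type in \cite{BK77,Ja97}. It shows that the particles leaving the tracer are nearly Poisson. Conservation laws, which also underlie the equilibrium bounds above, then confine the drift. The use of martingales in both time directions is in the spirit of \cite{LZ88}, and our last step is a version of Kolmogorov's cycle criterion for reversibility.

\medskip
\noindent{\bf Structure of the paper.} The assumptions and results are in \S2. In \S3 we derive the basic inequalities and treat an arbitrary mass. In \S4 we study a heavy tracer through the work that it does on the gas. In \S5 we compute its linear response and finish the proofs.

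\section{Main results}

\subsection{Assumptions}
Let $f(u)=(2\pi)^{-1/2}e^{-u^2/2}$ and $\alpha=2/(M+1)$.

\medskip
\noindent(\textbf{A1}) (\textbf{Dynamics}) \emph{Between collisions $M\dot V=F$, and the gas particles move freely. If the tracer meets a particle of velocity $u$, and $y=u-V$, then the new velocities are}
\begin{equation}\label{coll}
V'=V+\alpha y,\qquad u'=V'-y .
\end{equation}

\noindent(\textbf{A2}) (\textbf{Initial state}) \emph{We have $X_0=0$, and $V_0$ is centered Gaussian with variance $1/M$. The gas is an independent Poisson process with intensity $f(u)\,dx\,du$.}

\medskip
The gas particles pass through each other, which up to labels is the same as colliding elastically. We write $\mu$ for the initial law and $\E$ for its expectation.

\subsection{Main results}
Set
$$v_-=\liminf_{t\to\infty}X_t/t,\qquad v_+=\limsup_{t\to\infty}X_t/t .$$
The drag on a wall that moves through the gas with constant velocity $v$ is
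$$\Gamma(v)=2\int (v-u)|v-u|f(u)\,du .$$
Its derivative is comparable to $1+|v|$, and
$$\gamma:=\Gamma'(0)=2\int|u|^3f(u)\,du=\sqrt{32/\pi}=1/D .$$
Let $v_*=v_*(F)$ solve $\Gamma(v_*)=F$. It is comparable to $\min(F,\sqrt F)$.

Our first theorem holds for every mass.

\begin{theorem}\label{T1}
There are absolute constants $c,C>0$ such that for all $M>0$ and $F>0$, almost surely:

\noindent(a) $c\,v_*\le v_-\le v_+\le C v_*$;

\noindent(b) if $F\le1$, then
$$\sqrt{\frac{\pi}{32}}\,F-CF^2\le v_-\le v_+\le \frac{F}{\sqrt{2\pi}}+CF^2 .$$
\end{theorem}

Thus the mobility obeys the same bounds as the equilibrium diffusion coefficient. For a heavy tracer we can identify the velocity.

\begin{theorem}\label{T2}
(a) There is an absolute constant $C$ such that for all $M\ge39$ and $F>0$, almost surely $|v_\pm-v_*|\le C(1+v_*)M^{-1/2}$.

\noindent(b) For every $\eps>0$ there is $M_0$ such that for all $M\ge M_0$ and all $F>0$, almost surely
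$$(1-\eps)\,v_*(F)\le v_-\le v_+\le(1+\eps)\,v_*(F).$$
\end{theorem}

Part (a) says nothing about linear response. Part (b) does, and since $v_*(F)/F\to1/\gamma$ as $F\to0$, it gives the following.

\begin{corollary}[Einstein relation]\label{Ein}
With $D$ as in \eqref{D},
$$\lim_{M\to\infty}\ \limsup_{F\to0}\ \big\|v_\pm/F-D\big\|_{L^\infty(\mu)}=0 .$$
\end{corollary}

\begin{remark}
We do not prove that $v_-=v_+$ for a fixed $M$, or that the Einstein relation is exact for a fixed $M$.
\end{remark}

\subsection{Applications}

\noindent\textbf{Example 1. A piston in a tube.} Consider a flat piston of area $S$ in an infinite cylinder. Let the gas have density $n$, particle mass $m$ and inverse temperature $\beta$. Only the axial motion matters, so our results apply with velocity unit $(m\beta)^{-1/2}$ and force unit $nS/\beta$. Whatever the mass of the piston, its linear friction coefficient lies between $nS\sqrt{2\pi m/\beta}$ and $nS\sqrt{32m/\pi\beta}$. For a heavy piston it approaches the second value.

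\medskip
\noindent\textbf{Example 2. Strong forces.} Since $\Gamma(v)\sim2v^2$ as $v\to\infty$, Theorem \ref{T2} also contains Newton's quadratic law of resistance. Theorem \ref{T1} shows that no tracer, however light, runs away.

\section{Preliminary properties of the forced flow}

We describe configurations from the position of the tracer. Let $\Theta_t$ be the map that evolves a configuration for time $t$ and then reverses all velocities. It is an involution, and $X_s\circ\Theta_t=X_{t-s}-X_t$.

\begin{lemma}\label{dyn}
Almost surely the motion exists for all times, with finitely many collisions in bounded time intervals. For every measurable $Z\ge0$,
\begin{equation}\label{jac}
\E\big[Z\circ\Theta_t\cdot e^{-FX_t}\big]=\E Z .
\end{equation}
\end{lemma}

\begin{proof}
First put the system on a circle of length $n$. There are finitely many particles, and the kinetic energy stays bounded on bounded time intervals. By the usual argument for billiard flows \cite[Ch.~6]{CFS82}, the flow is defined almost everywhere and preserves Lebesgue measure. The kinetic energy grows by $FX_t$, which gives \eqref{jac}. In particular
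\begin{equation}\label{kin}
\E\, e^{MV_s^2/4-FX_s}=\sqrt2 .
\end{equation}
By Jensen's inequality $M\E V_s^2/4\le F\,\E X_s+1$. So $\E\int_0^t|V_s|\,ds$ is bounded uniformly in $n$, and $\max_{s\le t}|X_s|$ is tight.

Couple the circle with the line through the initial data in $[-n/2,n/2]$. Only finitely many free trajectories meet a given bounded region of space-time. With probability tending to one they are the same in both systems. Hence the motion on the line exists up to time $t$, and with probability tending to one it agrees locally with the motion on the circle. Now pass to the limit in \eqref{jac}, for $Z$ equal to a bounded local function times $\one\{|X_t|\le R\}$, and let $R\to\infty$.
\end{proof}

From now on $t$ is an integer, and we observe the motion on $[0,t]$. Each gas particle stays on one side of the tracer. Put $\vs=1$ on the right and $\vs=-1$ on the left. By \eqref{coll},
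\begin{equation}\label{mono}
\text{$\vs u$ increases at every collision of a particle.}
\end{equation}

For each particle that collides during $[0,t]$, record the time of its first collision and its velocity just before. These pairs $(s,u)$ form a point process $\Ni$. The times of the last collisions in $[0,t]$, with the velocities just after, form a point process $\No$. We write $\Ni(g)$ for the sum of $g$ over $\Ni$, and similarly for other measures. The conservation laws are
\begin{equation}\label{cons}
\begin{gathered}
\No(1)=\Ni(1),\qquad \No(\vs)=\Ni(\vs),\\
\No(u)-\Ni(u)=Ft-M(V_t-V_0),\\
\No((u-v)^2)-\Ni((u-v)^2)\le 2F(X_t-vt)+M(V_0-v)^2,
\end{gathered}
\end{equation}
where $v$ is any real number.

Let $\Li$ be the measure $f(u)|V_s-u|\,ds\,du$, restricted to those $(s,u)$ for which the line of slope $u$ through $(s,X_s)$ does not meet the path during $[0,s)$. Define $\Lo$ in the same way with $(s,t]$ in place of $[0,s)$. The map $\Theta_t$ exchanges $(\Ni,\Li)$ and $(\No,\Lo)$, up to the change $(s,u)\mapsto(t-s,-u)$.

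Let $\cF_s$ be generated by $V_0$ and the initial data of the particles that have collided by time $s$.

\begin{lemma}\label{comp}
Let $g(s,u)$ be predictable, with $|g|\le {\rm const}+u^2/4$. Then
$$\E\exp\big(\Ni(g)-\Li(e^g-1)\big)\le1 .$$
If $g$ vanishes for $|u|\le K$, this remains true when all the initial particles with $|u|\le K$ are added to $\cF_0$.
\end{lemma}

\begin{proof}
Adding a particle with initial data $(x,u)$ changes nothing until the first time $s$ at which $x+us=X_s$. It therefore does not change $g(s,u)$. The Mecke formula for Poisson processes and the substitution $x=X_s-us$ give $\E\Ni(g)=\E\Li(g)$ for predictable $g\ge0$. So $\Li$ is the compensator of $\Ni$. It is continuous in time, and hence the exponential is the value at time $t$ of a nonnegative local martingale started at $1$. The same proof gives the second claim.
\end{proof}

We say that a statement holds \emph{for large $t$} if almost surely it holds for all large integers $t$. Suppose $Z_t\ge0$ and $\E Z_t\le1$. By \eqref{jac} and the Borel--Cantelli lemma, for large $t$,
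\begin{equation}\label{BC}
\log Z_t\le2\log t,\qquad \log Z_t\circ\Theta_t\le FX_t+2\log t .
\end{equation}
In particular
\begin{align}
\Ni(g)&\le\Li(e^g-1)+2\log t,\label{in}\\
\No(g)&\le\Lo(e^g-1)+FX_t+2\log t .\label{out}
\end{align}
In \eqref{out}, $g$ must be predictable for the reversed motion. In both it may depend on $t$.

Let
$$r(u)=\max_{s\le t}(X_s-us),\qquad l(u)=\max_{s\le t}(us-X_s).$$
Relative to $f(u)\,du$, the velocity marginals of the two measures have the densities
\begin{equation}\label{marg}
\begin{array}{c|cc}
&\vs=1&\vs=-1\\ \hline
\Li& r(u)& l(u)\\
\Lo& r(u)+ut-X_t& l(u)-ut+X_t
\end{array}
\end{equation}
Note that $r+l\le|u|t+2\max_{s\le t}|X_s|$. Apply \eqref{in} to $\pm\lambda g$ with $\lambda$ arbitrarily small. For predictable $g$ with $|g|\le{\rm const}\,(1+u^2)$ we get
\begin{equation}\label{lln}
\Ni(g)=\Li(g)+o\big(t+\max_{s\le t}|X_s|\big).
\end{equation}

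\begin{lemma}\label{apr}
Almost surely $X_n\ge-O(\log n)$, and
$$|V_n|+\int_n^{n+1}|V_s|\,ds=O\big(\sqrt{|X_n|+\log n}\,\big).$$
In particular $v_-\ge0$, and $v_\pm$ can be computed along the integers.
\end{lemma}

\begin{proof}
By \eqref{kin}, the function $(1+s)^{-2}e^{MV_s^2/4-FX_s}$ almost surely has a finite sum over the integers and a finite integral. Put $d_n=\int_n^{n+1}|V_s|\,ds$. Using Jensen's inequality, we see that both $MV_n^2/4-FX_n$ and $Md_n^2/4-F(X_n+d_n)$ are at most $2\log n+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Write $\bar r=\int rf\,du$ and $\bar l=\int lf\,du$.

We first exclude runaway. Choose $t\to\infty$ so that $v_t:=X_t/t\to v_+$ and
$$X_s\le v_ts+o(t+|X_t|)\quad\text{for } s\le t .$$
If $v_+$ is finite, the second condition follows from the first. If $v_+=\infty$, take the integer record times of $X_t/t$ and use Lemma \ref{apr}. Along this sequence
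$$\bar r-X_t\le t\int(u-v_t)_+f(u)\,du+o(t+|X_t|).$$
Apply \eqref{out} to $g=2F\one\{\vs=1\}$. By \eqref{cons} and \eqref{lln} the left side is $2F\bar r+o(t+|X_t|)$. Rearranging,
$$FX_t\le(e^{2F}-1-2F)(\bar r-X_t)+o(t+|X_t|).$$
Since $\int(u-v)_+f\,du\le f(v)$ for $v\ge0$, we conclude that $v_+$ is finite and that $Fv_+\le(e^{2F}-1-2F)f(v_+)$. Considering $F\le1$ and $F\ge1$ separately, we get
\begin{equation}\label{up}
v_+\le2\min(F,\sqrt F).
\end{equation}
Consequently $-o(t)\le X_s\le v_+s+o(t)$ for $s\le t$, now along all integers $t$. So
\begin{equation}\label{rl}
r(u)\le((-u)_++v_+)t+o(t),\qquad l(u)\le u_+t+o(t).
\end{equation}

Next apply \eqref{out} to $g=F\vs$. The left side is $F(\bar r-\bar l)+o(t)$, and hence
$$(2\sinh F-F)X_t\le(e^F-1-F)\,\bar r+(e^{-F}-1+F)\,\bar l+o(t).$$
By \eqref{rl}, both $\bar r$ and $\bar l$ are at most $(f(0)+2F)t+o(t)$. This proves the upper bound in (b).

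For the lower bounds take $g=\theta u$ with $0<\theta\le1$. By \eqref{marg}, the measures $\Li$ and $\Lo$ have the same total velocity marginal. So \eqref{cons} and \eqref{lln} give
\begin{equation}\label{mom}
\No(u)=\Lo(u)+Ft+o(t).
\end{equation}
Then \eqref{out} yields
$$\theta F-Fv_-\le\int(e^{\theta u}-1-\theta u)(|u|+v_+)f\,du\le\theta^2\Big(\frac\gamma4+C\theta+Cv_+\Big).$$
The choice $\theta=2F/\gamma$ proves the lower bound in (b). Taking $\theta$ to be a small multiple of $F$ proves the lower bound in (a) on any bounded range of $F$.

Finally let $F$ be large. By \eqref{cons}, \eqref{lln}, \eqref{up} and \eqref{rl},
$$\No(1)\le C\sqrt F\,t,\quad \No(u)\ge(F-C\sqrt F)t,\quad \No(u^2)\le2FX_t+C\sqrt F\,t .$$
The inequality $\No(u)^2\le\No(1)\No(u^2)$ now gives $v_-\ge c\sqrt F$.
\end{proof}

\section{Properties of a heavy tracer}

From now on $M\ge39$, that is, $\alpha\le1/20$.

\subsection{The work done on the gas}
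We show that any departure from uniform motion transfers extra energy to the gas. By \eqref{mono}, it is enough to look at first collisions.

Fix a reference velocity $v$. For $u\ne v$ put
$$w=|u-v|,\qquad \xi=\sgn(v-u),\qquad Y_s=\xi(V_{s-}-v).$$
Let $E_u$ be the set of times $s$ at which $\xi(X_s-us)$ exceeds all its earlier values. These are the times at which a line of slope $u$ on the side $\xi$ first meets the path. Almost everywhere on $E_u$ we have $|V_s-u|=Y_s+w$. After a collision on the side $\xi$,
$$\xi(u'-v)=w+2Y_s-\alpha(w+Y_s).$$
Define the predictable function
$$g(s,u)=\big(w+2\min(Y_s,w)-2\alpha w\big)^2\,\one\{Y_s\ge-2w/5\}.$$
If $g>0$ at a first collision, then $\vs=\xi$ and $w/10\le\sqrt g\le3w$. Moreover, by \eqref{mono},
\begin{equation}\label{after}
\text{all later velocities $u'$ of that particle satisfy }\ \vs(u'-v)\ge\sqrt g .
\end{equation}
For an interval $W=[a,b]$ let $\Delta=X_b-X_a-v|W|$ and
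$$Q_u(W)=w^2|W\setminus E_u|+\int_{W\cap E_u}\min(Y_s^2,w^2)\,ds .$$

\begin{lemma}\label{work}
If $a=0$ or $a\in E_u$, then
$$\int_{W\cap E_u}|V_s-u|\,\big(g-(1-12\alpha)w^2\big)\,ds\ \ge\ 4\xi w^2\Delta+wQ_u(W).$$
\end{lemma}

\begin{proof}
We claim that for $Y\ge-w$,
$$(Y+w)\big(g-(1-12\alpha)w^2\big)\ge4w^2Y+w\min(Y^2,w^2).$$
If $-2w/5\le Y\le w$, the left side is at least $4Y(Y+w)^2=4w^2Y+4Y^2(2w+Y)$. If $Y>w$, it is at least $8w^2(Y+w)$. If $-w\le Y<-2w/5$, it is at least $-w^2(Y+w)$, and we use $w^3+5w^2Y+wY^2\le0$. This proves the claim.

The integral of $Y_s+w$ over $W\cap E_u$ is the increase of the running maximum of $\xi(X_s-us)$ on $W$. Hence
\begin{equation}\label{rec}
\int_{W\cap E_u}(Y_s+w)\,ds\ge w|W|+\xi\Delta ,
\end{equation}
with equality if $b\in E_u$. So $\int_{W\cap E_u}Y_s\,ds\ge\xi\Delta+w|W\setminus E_u|$, and the lemma follows by integrating the claim.
\end{proof}

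\begin{proposition}\label{global}
For each $v$ and for large $t$,
$$0\le\int wQ_u([0,t])f(u)\,du\le2\big(F-\Gamma(v)\big)(X_t-vt)+C\alpha(1+|v|+v_*)^3t ,$$
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
For a particle with $\vs=\xi$, the quantity $(u-v)^2$ grows in total by at least $g-w^2$, by \eqref{after}. For a particle with $\vs=-\xi$ it does not decrease, by \eqref{mono}. So \eqref{cons} and \eqref{lln} give
$$\Li\big((g-w^2)\one\{\vs=\xi\}\big)\le2F(X_t-vt)+o(t).$$
Now integrate Lemma \ref{work} against $f(u)\,du$. We have $4\int\xi w^2f\,du=2\Gamma(v)$, and $\Li(w^2)\le C(1+|v|+v_*)^3t$ by \eqref{rl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(a)]
Apply Proposition \ref{global} with $v=v_*\pm\sqrt\alpha\,(1+v_*)$. Then $\pm(\Gamma(v)-F)\ge c\sqrt\alpha\,(1+v_*)^2$, and so $\pm(X_t/t-v)\le C\sqrt\alpha\,(1+v_*)$ for large $t$.
\end{proof}

\subsection{Good times}
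In the rest of the paper, until the last proof, $F\le1$ and $v=0$. By \eqref{up}, both right sides in \eqref{BC} are at most $3F^2t$ for large $t$. We use this as follows:

\medskip
\noindent(\textbf{R}) \emph{An estimate derived from variables with $\E Z_t\le1$, using only that $\log Z_t\le3F^2t$, holds for the reversed motion as well.}

\medskip
For example, let $\cU_\ell$, $\ell\ge1$, be the family of unions of subintervals of $[0,t]$ that have integer endpoints and length at least $\ell$. For $0<\lambda\le1$,
$$\sum_{U\in\cU_\ell}e^{-\lambda^2|U|}\le\Big(1+\sum_{n\ge\ell}e^{-\lambda^2n}\Big)^t\le\exp\big(2\lambda^{-2}e^{-\lambda^2\ell}t\big).$$
Sum the exponentials of Lemma \ref{comp} for $\lambda h\one_U$ with these weights, where $\lambda h$ is as in that lemma. For large $t$, and simultaneously for all $U\in\cU_\ell$, we get
\begin{equation}\label{union}
\lambda N(h\one_U)\le\Lambda\big((e^{\lambda h}-1)\one_U\big)+\lambda^2|U|+\big(2\lambda^{-2}e^{-\lambda^2\ell}+3F^2\big)t .
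\end{equation}
Here $(N,\Lambda)$ is either the incoming or the outgoing pair.

Fix $0<K<1$. Let $G^-$ be the set of $s\in[0,t]$ such that
$$|X_{s'}-X_s|\le K|s'-s|$$
for all $s'\in[0,s]$. Let $G^+$ be defined by the same condition for all $s'\in[s,t]$. Times in the closed set $G=G^-\cap G^+$ are called \emph{good}. Almost everywhere on $G$ we have $|V_s|\le K$. Put $B=[0,t]\setminus G$. A \emph{gap} is a component of $B$ whose endpoints are both good, and $B_\ell$ is the union of the gaps of length at least $\ell$.

\begin{lemma}\label{max}
Let either $W$ be the closure of a gap and $\kappa=0$, or $W=[0,t]$ and $\kappa=\max_{[0,t]}X-\min_{[0,t]}X$. Then for $w>K$,
$$K|B\cap W|\le7\sqrt{|W|\,\big(Q_w(W)+Q_{-w}(W)\big)}+2\kappa .$$
\end{lemma}

\begin{proof}
Let $E$ be the closed set of $s\in W$ with $|X_{s'}-X_s|\le w(s-s')$ for all $s'\le s$. It contains $W\cap E_w\cap E_{-w}$ and the left endpoint of $W$. Put $h=|V|$ on $E$ and $h=w$ on $W\setminus E$. Then $h\le w$ almost everywhere, and $\int_Wh^2\le Q_w(W)+Q_{-w}(W)$.

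Let $(s_1,s_2)$ be a component of $W\setminus E$ with $s_2\in E$. On it $|X_s-X_{s_2}|\le w(s_2-s)$, and hence $|X_s-X_{s_1}|\le2w(s_2-s_1)$. Place an atom of mass $2w(s_2-s_1)$ at $s_1$. If $W\setminus E$ has a component $(s_1,t]$, place an atom of mass $\kappa$ at $s_1$. Let $m$ be the sum of $h\,ds$ and these atoms.

For $s\in E$ and $s'\in W$, the distance $|X_{s'}-X_s|$ is at most the $m$-mass of the closed interval between $s$ and $s'$. It is enough to test goodness of $s$ against $s'\in W$, because the endpoints of $W$ are good or are the endpoints of $[0,t]$. So the maximal function of $m$ exceeds $K$ on $B\cap E$. The Hardy--Littlewood inequality gives
$$K|B\cap E|\le2m(W)\le2\int_Eh+6w|W\setminus E|+2\kappa .$$
Adding $K|W\setminus E|$, we obtain $K|B\cap W|\le7\int_Wh+2\kappa$. Now use the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{gaps}
There is an absolute constant $K_0>0$ such that the following holds for each $K\le K_0$.

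\noindent(a) Let $\delta>0$. If $M$ is large enough and $F$ is small enough, then for large $t$ at most $\delta t$ of the intervals $[n,n+1]$ meet $B$.

\noindent(b) There are $c_K,C_K>0$ such that, if $M\ge C_K$ and $\ell\ge1$, then for large $t$ the set $B_\ell$ is contained in some $U\in\cU_\ell$ with
$$|U|\le C_K\big(e^{-c_K\ell}+F^2\big)t .$$
\end{proposition}

\begin{proof}
(a) By Proposition \ref{global} and \eqref{up}, there is $w\in[1,2]$ with
$$Q_w([0,t])+Q_{-w}([0,t])\le C(\alpha+F^2)t .$$
Since $\kappa\le3Ft$, Lemma \ref{max} gives $|B|\le C(\sqrt\alpha+F)t/K$. This also holds with $K/2$ in place of $K$.

By \eqref{mono} and \eqref{cons}, the total variation of $V$ on $[0,t]$ is at most
$$\big(Ft+\Ni(|u|)+\No(|u|)\big)/M\le Ct/M .$$
So all but $\delta t$ of the intervals $[n,n+1]$ have two properties. They contain a time $s_0$ that is good for $K/2$ and has $|V_{s_0}|\le K/2$. And $V$ varies by at most $K/2$ on $[n-4,n+5]$.

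Let $s$ lie in such an interval. If $|s'-s|\le4$, then $|X_{s'}-X_s|\le K|s'-s|$ because $|V|\le K$ in between. Otherwise we compare with $X_{s_0}$ and get $|X_{s'}-X_s|\le\frac K2(|s'-s|+2)\le K|s'-s|$. Thus $s$ is good.

(b) Put $g_1=g\,\one\{|u|>10K\}$ and $\phi=u^2\one\{\vs u>K\}$. Let $(a,b)$ be a gap and $W=[a,b]$. Suppose that a particle first collides in $(a,b)$, with $g_1>0$. By \eqref{after}, from then on $\vs u\ge\sqrt{g_1}>K$. Since $b\in G^+$, it cannot collide after time $b$. Therefore
\begin{equation}\label{count}
\Ni(g_1\one_{(a,b)})\le\No(\phi\one_{(a,b]}).
\end{equation}

The compensators satisfy the opposite inequality. For $|u|>K$ both $a$ and $b$ lie in $E_u$, so \eqref{rec} is an equality. The same holds for the reversed path. The terms containing $\Delta$ cancel between $u$ and $-u$. Thus
$$\Lo(\phi\one_W)=|W|\int_{|u|>K}|u|^3f\,du,$$
while Lemmas \ref{work} and \ref{max} give
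$$\Li(g_1\one_W)\ge|W|\Big((1-12\alpha)\int_{|u|>10K}|u|^3f\,du+\frac{K^2}{49}\int_{10K}^\infty uf\,du\Big).$$
The difference is at least $(cK^2-CK^4-C\alpha)|W|$. For $K\le K_0$ and $M\ge C_K$ we get
\begin{equation}\label{excess}
\Li(g_1\one_W)-\Lo(\phi\one_W)\ge cK^2|W| .
\end{equation}

Let $\ell\ge3$. Round the gaps of $B_\ell$ outwards and inwards to integer endpoints. This gives $U\in\cU_\ell$ and $U'\in\cU_{\ell-2}$. The lines that meet the path within unit time of a good time have velocity marginal at most $2(|u|+K)f(u)\,du$. So the rounding changes the compensators above by at most $C|B_\ell|/\ell$ in total. Similarly, for $|u|>K$ the velocity marginals of $\Li$ and $\Lo$ on $U$ are at most $C|B_\ell|(1+|u|)f(u)\,du$.

Let $\lambda\le1/36$. Apply \eqref{union} to the outgoing pair with $h=\phi$ on $U$, and to the incoming pair with $h=-g_1$ on $U'$. Together with \eqref{count} and \eqref{excess}, this gives
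$$cK^2|B_\ell|\le C(\lambda+1/\ell)|B_\ell|+C\lambda^{-3}\big(e^{-\lambda^2\ell}+F^2\big)t .$$
Choose $\lambda$ to be a small multiple of $K^2$. Since $|U|\le2|B_\ell|$, the claim follows once $\ell$ exceeds a large multiple of $K^{-2}$. For smaller $\ell$ take $U=[0,t]$ and increase $C_K$.
\end{proof}

\section{Linear response of a heavy tracer}

Fix $K\le K_0$ and $L\ge1$. In this section constants may depend on $K$ and $L$. We write $\os$ for a deterministic quantity that tends to zero as $M\to\infty$ and $F\to0$ in any manner. All estimates hold for large $t$. Put
$$R(h)=\frac1t\big(\No(h)-\Lo(h)\big).$$
By \eqref{cons}, \eqref{marg}, \eqref{lln} and \eqref{mom},
\begin{equation}\label{two}
R(\vs)=2X_t/t+o(1),\qquad R(u)=F+o(1).
\end{equation}
We will show that $R(h)=\os F$ for a family of functions $h$ that is large enough to relate these two quantities.

\subsection{The future of a time in $G^-$}
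Call a particle \emph{slow} if $|u|\le K$. Let $\sigma_s$ be the configuration of slow particles at time $s$, seen from the tracer. We add $\sigma_0$ to $\cF_0$, so that $\sigma_s$ is adapted. A collision is \emph{fast} if
$$|V_{s-}|<K,\qquad |V_{s+}|<K,\qquad 3K\le|y|\le L .$$
In a fast collision $|u|,|u'|>2K$, so $\sigma_s$ does not change.

Given $(V,\sigma)$, consider the following auxiliary system. The tracer starts at $0$ with velocity $V$ and is pulled by the force $F$. The gas consists of $\sigma$ and a Poisson process with intensity $f(u)\,dx\,du$ on the region
$$\mathcal{A}=\{(x,u):|u|>K,\ xu<0\}.$$
Let $\tau=\inf\{s>0:|X_s|>Ks\}$, with $\tau=0$ if the motion is undefined before that time. Let $T$ be the largest power of $2$ with $T\le F^{-1/4}$, and put
$$p^+(V,\sigma)=\mathbb{P}(\tau>T).$$
Let $p^-$ be the function $p^+$ with all velocities in its argument reversed.

By Proposition \ref{gaps}(a) there is $\delta=\os$, $\delta>0$, such that at most $\delta t/2$ unit intervals meet $B$. Put $I=[\delta t,(1-\delta)t]$. Then every component of $B$ that meets $I$ is a gap.

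\begin{lemma}\label{repl}
Let $\nu$ be either Lebesgue measure on $G^-\cap I$ or the counting measure of the fast collisions in $G^-\cap I$. Then $\nu(B)\le\os\,t$, and for every optional process $\varphi$ with $|\varphi|\le1$,
$$\Big|\int\varphi_s\big(\one_{G^+}(s)-p^+(V_{s+},\sigma_s)\big)\,\nu(ds)\Big|\le\os\,Ft .$$
The same holds for the reversed motion, that is, with $G^+$ and $G^-$ exchanged and with $p^-(V_{s-},\sigma_s)$ in place of $p^+(V_{s+},\sigma_s)$.
\end{lemma}

\begin{proof}
Let $\tau_s$ be the infimum of those $z\in(0,t-s]$ for which $|X_{s+z}-X_s|>Kz$. Thus $G^+=\{s:\tau_s=\infty\}$.

\emph{The conditional law of $\tau_s$.} If $s\in G^-$, then the lines that lie in $\mathcal A$ at time $s$ have not met the path. We use the strong Markov property of Poisson processes: given its restriction to a stopping set, the process outside that set is Poisson with the original intensity \cite[Appendix]{LPY23}. So at any stopping time $s$, on the event $\{s\in G^-\}$, the particles in $\mathcal A$ are Poisson given $\cF_s$. The other particles with $|u|>K$ move away from the tracer, and cannot be hit up to time $s+\tau_s$. Hence, on $[0,T]$, the conditional law of $\tau_s$ is that of $\tau$ in the auxiliary system started from $(V_{s+},\sigma_s)$.

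Put $D_1=[0,1]$ and $D_\ell=(\ell/2,\ell]$ for $\ell=2,4,\dots,T$. Let $\pi_\ell(s)$ be the probability that $\tau\in D_\ell$ in that auxiliary system. Then
\begin{equation}\label{dec}
p^+-\one_{G^+}=\sum_{\ell}\big(\one\{\tau_s\in D_\ell\}-\pi_\ell(s)\big)+\one\{T<\tau_s<\infty\}.
\end{equation}

\emph{The size of the bad sets.} A fast collision in $G^-$ is a first collision, so such collisions have intensity at most $L$. The set $B$ lies in a union of at most $\delta t$ unit intervals, and there are $e^{\os t}$ such unions. Summing the exponentials of Lemma \ref{comp} over them gives $\nu(B)\le\os\,t$. Likewise, Proposition \ref{gaps}(b) and \eqref{union} with $\lambda=1$ give
$$\nu(B_\ell)\le C(e^{-c\ell}+F^2)t .$$
If $z<\tau_s<\infty$, then $[s,s+z]$ contains no good time, since otherwise $s\in G^+$. For $s\in I$ this means that $s\in B_z$. So the last term of \eqref{dec} has integral at most $C(e^{-cT}+F^2)t=\os\,Ft$. Moreover
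$$\nu\{s:\tau_s\in D_\ell\}\le\beta_\ell\,t,\qquad\text{where }\ \beta_\ell=\min\big(\os,\,Ce^{-c\ell}\big)+CF^2 .$$

\emph{One scale.} Fix $\ell$, and cut $[0,t]$ into consecutive blocks $W_i$ of length $\ell$. Let $\E_i$ be the conditional expectation at the start of $W_i$. Put $\nu_i=\nu(W_i)$ and
$$S_i=\nu\{s\in W_i:\tau_s\in D_\ell\},\qquad m_i=\E_iS_i,$$
$$d_i=\int_{W_i}\varphi_s\big(\one\{\tau_s\in D_\ell\}-\pi_\ell(s)\big)\,\nu(ds).$$
Then $\E_id_i=0$, $\E_i|d_i|\le2m_i$ and $|d_i|\le\nu_i$. The variable $\nu_i$ is either at most $\ell$, or conditionally dominated by a Poisson variable of mean $L\ell$. So for $0<\lambda\le1/\ell$, by the Cauchy--Schwarz inequality,
$$\E_i\,d_i^2e^{\lambda|d_i|}\le(2m_i)^{1/2}\big(\E_i\,\nu_i^3e^{2\lambda\nu_i}\big)^{1/2}\le C\ell^{3/2}m_i^{1/2}.$$
It follows that
$$\E_ie^{\pm\lambda d_i}\le\exp\big(C\lambda^2\ell^{3/2}m_i^{1/2}\big),\qquad \E_ie^{-FS_i}\le\exp\big(-Fm_i+CF^2\ell^2\big).$$
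The variables $S_i$ and $d_i$ are known at the start of $W_{i+3}$. So these bounds give exponential supermartingales along each residue class of $i$ modulo $3$. By \eqref{BC}, the second one yields $\sum m_i\le(\beta_\ell+CF\ell)t$.

Put $a_\ell=\ell^{1/2}(\beta_\ell+F\ell)^{1/4}$. The first bound and the Cauchy--Schwarz inequality give
$$\Big|\sum_id_i\Big|\le C\lambda\ell^{3/2}\sum_im_i^{1/2}+\frac{9F^2t}{\lambda}\le\Big(C\lambda a_\ell^2+\frac{9F^2}\lambda\Big)t .$$
Take $\lambda=F/a_\ell$, which is at most $F^{3/4}\le1/\ell$. Then $|\sum d_i|\le Ca_\ell Ft$.

Finally, summing over the dyadic values of $\ell$,
$$\sum_\ell a_\ell\le\sum_\ell\ell^{1/2}\min\big(\os,Ce^{-c\ell}\big)^{1/4}+CF^{1/4}T^{3/4}=\os .$$
This proves the forward statement. The conclusions of Proposition \ref{gaps} are invariant under time reversal, so the reversed statement follows from (\textbf{R}).
\end{proof}

By Proposition \ref{gaps}(a), applied with arbitrarily small values of $K$, there is a set $G'\subset G\cap I$ such that
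\begin{equation}\label{Gp}
|G'|\ge(1-\os)\,t,\qquad |V_s|\le\os\ \text{ on }G' .
\end{equation}

\begin{lemma}\label{near}
For both signs,
$$\int_{G'}\Big(1-p^\pm(V_s,\sigma_s)+\int_{3K\le|y|\le L}\big(1-p^\pm(V_s+\alpha y,\sigma_s)\big)\,dy\Big)ds\le\os\,t .$$
\end{lemma}

\begin{proof}
Lemma \ref{repl} with $\varphi=1$ gives $\int(1-p^+)\,d\nu\le\os\,t$. For Lebesgue measure this bounds the first term. For the counting measure the integral equals $\Ni(h)$, where $h$ is predictable and $0\le h\le1$. Lemma \ref{comp} applied to $-h$ gives
$$\Li(1-e^{-h})\le\Ni(h)+3F^2t\le\os\,t .$$
On $G'$, every $y$ with $3K\le|y|\le L$ gives a fast collision. Its intensity is $f(V_s+y)|y|\ge c$, and $h=1-p^+(V_s+\alpha y,\sigma_s)$. This bounds the second term. For $p^-$ use the reversed motion and the symmetry of the range of $y$.
\end{proof}

\subsection{Cycles of three collisions}
Let $\zeta$ be a continuous function on the plane $y_1+y_2+y_3=0$. We call it \emph{admissible} if it is invariant under cyclic permutations and its support is compact and avoids the lines $y_i=0$. Put
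$$g_\zeta(u)=\frac1{|u|f(u)}\int\zeta(-u,z,u-z)\,dz .$$

\begin{proposition}\label{cycle}
If $\zeta$ is admissible, then $|R(g_\zeta)|\le\os\,F$ for large $t$.
\end{proposition}

\begin{proof}
Choose $K\le K_0$ and $L\ge1$ so that $3K\le|y_i|\le L$ on the support of $\zeta$. Let $\chi(V,\sigma)$ be the indicator of the set where $|V|<K$ and both $p^\pm(V,\sigma)\ge1/2$. Define
$$J(V,y,\sigma)=\int\zeta(y,z,-y-z)\prod_{i=1}^3\chi(V_i,\sigma)\,e^{-MV_i^2/6}\,dz,$$
where $V_1=V$, $V_2=V+\alpha y$ and $V_3=V+\alpha(y+z)$. This is a superposition of flows around triangles in velocity space. By cyclic invariance it has no divergence:
\begin{equation}\label{div}
\int J(V,y,\sigma)\,dy=\int J(V-\alpha y,y,\sigma)\,dy=:e^{-MV^2/2}\,k(V,\sigma).
\end{equation}
To a collision \eqref{coll} we assign the number
\begin{equation}\label{j}
j=\frac{J(V,y,\sigma)}{e^{-MV^2/2}f(u)\,|y|}=\frac{J(V'-\alpha y,y,\sigma)}{e^{-MV'^2/2}f(u')\,|y|}.
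\end{equation}
The two expressions agree by conservation of energy. The number $j$ vanishes unless the collision is fast and $\chi=1$ before and after it. Since $M\alpha\le2$, on the support of $\zeta$ we have
\begin{equation}\label{expo}
M|V_i^2-V_{i'}^2|\le C(|V_i|+\alpha).
\end{equation}
So $j$ and $k$ are bounded uniformly in $M$ and $F$. Also $k$ vanishes where $\chi=0$.

Write $p_s^\pm=p^\pm(V_{s\pm},\sigma_s)$. Consider the following sums over collisions, and the corresponding integrals:
$$\Sigma^-=\sum_{s\in G^-\cap I}\frac j{p^-_s},\qquad \Sigma=\sum_{s\in G\cap I}\frac j{p^-_sp^+_s},\qquad \Sigma^+=\sum_{s\in G^+\cap I}\frac j{p^+_s},$$
$$A^-=\int_{G^-\cap I}\frac k{p^-_s}\,ds,\qquad A=\int_{G\cap I}\frac k{p^-_sp^+_s}\,ds,\qquad A^+=\int_{G^+\cap I}\frac k{p^+_s}\,ds .$$
Apply Lemma \ref{repl} in both time directions, with $\varphi$ a constant multiple of $j/(p^-p^+)$ or of $k/(p^-p^+)$. We get
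$$|\Sigma^\pm-\Sigma|+|A^\pm-A|\le\os\,Ft .$$

At a time in $G^-$, no line with $|u|>K$ through the tracer has met the path before. So $\Sigma^-$ is the sum of a bounded predictable function over $\Ni$. By the first forms of \eqref{div} and \eqref{j}, its compensator is $A^-$. Hence $\Sigma^--A^-=o(t)$ by \eqref{lln}.

In the same way $\Sigma^+=\No(g^*)$, where $g^*=\one_{G^+\cap I}\,j/p^+_s$ is regarded as a function of $(s,u')$. This function is predictable for the reversed motion. By the second forms of \eqref{div} and \eqref{j}, $\Lo(g^*)=A^+$. Altogether,
\begin{equation}\label{gstar}
|R(g^*)|\le\os\,F .
\end{equation}

It remains to compare $g^*$ with $g_\zeta$. Both are bounded and vanish unless $K<|u|\le L+1$. On this range of velocities $\Lo$ has density $f(u)|V_s-u|$ over $G'$. By \eqref{marg}, \eqref{rl} and \eqref{Gp}, this accounts for all but $\os\,t$ of its mass on that range.

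Let $s\in G'$. Then $y=V_s-u=-u+\os$, and the Gaussian factors in $j$ multiply to $1+\os$ by \eqref{expo}. The vertices of the triangle are $V_s-\alpha y$, $V_s$ and $V_s+\alpha z$. By Lemma \ref{near}, we have $\chi=1$ at all three, except on a set of $(s,y,z)$ of measure $\os\,t$. Therefore
$$\Lo\big((g^*-g_\zeta)^2\big)\le\eta\,t\qquad\text{for some }\eta=\os\text{ with }\eta\ge F .$$
Apply \eqref{out} to $\pm\lambda(g^*-g_\zeta)$ with $\lambda=F/\sqrt\eta\le1$. This gives
$$|R(g^*-g_\zeta)|\le C\lambda\eta+3F^2/\lambda\le C\sqrt\eta\,F .$$
Together with \eqref{gstar}, this proves the proposition.
\end{proof}

\begin{lemma}\label{dense}
The function $\sgn u-2u/\gamma$ lies in the closure of the linear space $\{g_\zeta:\zeta\text{ admissible}\}$ in $L^2(|u|f(u)\,du)$.
\end{lemma}

\begin{proof}
Let $\psi$ be orthogonal to every $g_\zeta$. By cyclic invariance, the function $\sum_i\psi(-y_i)$ integrates to zero against every admissible $\zeta$. So
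$$\psi(x)+\psi(z)+\psi(-x-z)=0\quad\text{for almost all }(x,z).$$
The function $\psi$ is locally integrable away from $0$. Integrating over $z\in[1,2]$ shows that it is also integrable near $0$. Applying $\partial_x\partial_z$ in the sense of distributions gives $\psi''=0$, and then the equation forces $\psi$ to be a multiple of $u$. Finally,
$$\int(\sgn u-2u/\gamma)\,u\,|u|f(u)\,du=1-1=0 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b)]
Let $\eps>0$. By Lemma \ref{dense}, choose an admissible $\zeta$ such that $\sgn u-2u/\gamma-g_\zeta$ has norm at most $\eps$ in $L^2(|u|f\,du)$. Put $h=\vs-2u/\gamma-g_\zeta$.

By \eqref{marg} and \eqref{rl}, the velocity marginal of $\Lo$ on the side $\vs$ is at most $((\vs u)_++3F)\,t\,f(u)\,du$. Take $\lambda=F/\eps$. If $F$ is small enough in terms of $\eps$ and $\zeta$, then
$$\Lo\big(e^{\pm\lambda h}-1\mp\lambda h\big)\le\lambda^2\eps^2t .$$
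So \eqref{out} gives $|R(h)|\le\lambda\eps^2+3F^2/\lambda=4\eps F$. By \eqref{two} and Proposition \ref{cycle}, there are $M_1$ and $F_1>0$ such that for $M\ge M_1$ and $F\le F_1$, almost surely
$$|v_\pm-F/\gamma|\le3\eps F .$$
After decreasing $F_1$ we also have $|v_*-F/\gamma|\le\eps F$ for $F\le F_1$.

For $F\ge F_1$ the ratio $(1+v_*)/v_*$ is bounded. So part (a) gives $|v_\pm-v_*|\le\eps v_*$ for all these $F$, once $M$ is large enough. Since $\eps$ is arbitrary, the theorem is proved.
\end{proof}

\end{document}
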